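\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\title{Generic representations and the limits of spectral classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathbb U}
\newcommand{\E}{\mathbb E}
\newcommand{\ku}{\mathcal}
\newcommand{\inv}{^{-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Rep}{{\rm Rep}}
\newcommand{\Isom}{{\rm Isom}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}

\begin{document}

\begin{abstract}
We prove that no non-meagre set of measure-preserving transformations can be classified up to isomorphism by operators on Hilbert space. Suppose that sequences of operators are assigned to the transformations in such a set, in a Baire measurable way, so that isomorphic transformations receive unitarily equivalent sequences. Then there are continuum many pairwise disjoint transformations whose sequences are all unitarily equivalent. In particular, isomorphism of rank one transformations, although Borel, is not Borel reducible to unitary equivalence. The theorem holds for actions of any countable amenable group with infinite centre, and has an analogue for isometric actions of any countably infinite group on the Urysohn space. It fails for measure-preserving actions of non-Abelian free groups and of some amenable groups. The proofs rest on a general obstruction to unitary classification, formulated in terms of expander graphs.
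\end{abstract}

\maketitle

\section{Introduction}

\subsection{Representations and their unitary invariants}
Let $\Gamma$ be a countable group and $G$ a Polish group. The homomorphisms from $\Gamma$ to $G$ form a Polish space $\Rep(\Gamma,G)\subseteq G^\Gamma$, on which $G$ acts continuously by
$$
(g\cdot\pi)(\gamma)=g\pi(\gamma)g\inv.
$$
C. Rosendal \cite{rosendal} showed that this action has a comeagre orbit when $G$ is the isometry group of the rational Urysohn space and $\Gamma$ is finitely generated with the Ribes--Zalesski\u\i{} property, for example finitely generated Abelian. Up to a meagre set, there is then only one representation. If instead $G$ is the isometry group of the complete Urysohn space, or the automorphism group of a probability space, then for infinite Abelian $\Gamma$ all orbits are meagre. The problem becomes to classify the representations in some comeagre set by invariants.

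One possibility is to use countable structures as invariants, and G. Hjorth's theory of turbulence \cite{hjorthbook} provides an obstruction to this. Another is to use operators on Hilbert space, or the measure classes attached to them by the spectral theorem. Turbulence does not exclude this second possibility, since unitary equivalence is itself generically turbulent \cite{KS}. Our purpose is to give an obstruction that does.

Let $\ku U$ be the unitary group of a separable infinite-dimensional Hilbert space $\ku H$, with the strong operator topology. For sequences $a=(a_k)$ and $b=(b_k)$ in $\ku U^\N$, we write $a\cong b$ if there is $u\in\ku U$ with $u^*au=b$, meaning that $u^*a_ku=b_k$ for all $k$.

\begin{defi}
Suppose a Polish group $G$ acts continuously on a Polish space $\ku X$ and $B\subseteq\ku X$ has the Baire property. A {\em unitary invariant} on $B$ is a Baire measurable map $I\colon B\to\ku U^\N$ such that $I(x)\cong I(y)$ whenever $x,y\in B$ lie in the same orbit. It is {\em complete} if the converse implication also holds.
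\end{defi}

Nothing is assumed about how $I(x)$ is obtained from $x$. The definition covers invariants that are unitary representations of any fixed countable group. By taking Cayley transforms of real and imaginary parts, it covers arbitrary sequences of bounded operators, and hence representations of a separable $C^*$-algebra. It also covers measure class invariants, since the class of a measure $\nu$ on the circle is coded by multiplication by $z$ on $L^2(\nu)\otimes\ell^2$.

\subsection{Measure-preserving actions}
Fix a standard non-atomic probability space $(X,\mu)$. We ignore null sets and give $\Aut(\mu)$ the weak topology, in which the sets
$$
\{h\mid \mu(h\inv P\triangle g\inv P)<\eps\text{ for all }P\in\ku P\},
$$
for $\eps>0$ and $\ku P$ a finite algebra of measurable sets, form a neighbourhood basis at $g$. The Koopman representation embeds $\Aut(\mu)$ as a closed subgroup of the unitary group of $L^2(\mu)$. A {\em coupling} is a probability measure on $X\times X$ with both marginals $\mu$. Two actions $\pi,\sigma\in\Rep(\Gamma,\Aut(\mu))$ are {\em disjoint} if $\mu\times\mu$ is the only coupling invariant under all $\pi(\gamma)\times\sigma(\gamma)$. Disjoint actions have no common non-trivial factor and, in particular, are not conjugate.

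We shall use two standard facts. First, if $\phi\colon X_1\to X$ is a measure-preserving map from a standard non-atomic probability space and $\ku P$ is a finite algebra, then there is an isomorphism $\theta\colon X_1\to X$ that {\em agrees with $\phi$ on $\ku P$}, that is, $\theta\inv P=\phi\inv P$ for all $P\in\ku P$. One simply defines $\theta$ separately over each atom of $\ku P$. Second, if $\Gamma$ is infinite and amenable, the conjugates of a Bernoulli shift are dense in $\Rep(\Gamma,\Aut(\mu))$ (see \cite{FW,global}). So every non-empty open set contains a free mixing action.

The problem of classifying the elements of $\Aut(\mu)=\Rep(\Z,\Aut(\mu))$ goes back to J. von Neumann \cite{neumann}, who solved it for ergodic transformations with discrete spectrum by means of the Koopman operator. That particular unitary invariant is not complete on any comeagre set, because, by A. del Junco \cite{junco}, a generic transformation is disjoint from its inverse. Hjorth \cite{hjorth} ruled out classification by countable structures, and M. Foreman and B. Weiss \cite{FW} did so on every comeagre set, for all infinite amenable groups. Foreman, D. Rudolph and Weiss \cite{FRW} then proved that conjugacy of ergodic transformations is not a Borel relation. Since $\cong$ is Borel \cite{HT}, there is no complete Borel unitary invariant on the set of all ergodic transformations.

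However, it is also shown in \cite{FRW} that conjugacy {\em is} Borel on the comeagre set of rank one transformations. These results therefore leave open whether generic transformations admit a classification in the style of the spectral theorem, by some operators other than Koopman's.

\subsection{The Urysohn space}
We let $\U$ denote either the complete Urysohn space or the Urysohn sphere, its analogue of diameter $1$, and give $\Isom(\U)$ the topology of pointwise convergence. Every isometry between finite subsets of $\U$ extends to an element of $\Isom(\U)$. Moreover, by V. V. Uspenski\u\i{} \cite{uspenskii,uspenskii2}, if $\Gamma$ acts by isometries on a separable metric space $Y$, of diameter at most $1$ in the case of the sphere, then $Y$ embeds isometrically in $\U$ in such a way that the action extends to $\U$.

For the Urysohn space and infinite $\Gamma$, J. Melleray \cite{melleray} proved that all orbits in $\Rep(\Gamma,\Isom(\U))$ are meagre, and M. Doucha and M. Malicki \cite{DM} established generic turbulence.

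\subsection{Results}
Our main theorem excludes all unitary invariants at once.

\begin{thm}\label{main}
Let $\Gamma$ be a countable amenable group with infinite centre, for example $\Gamma=\Z$, and let $I$ be a unitary invariant on a non-meagre set $B\subseteq\Rep(\Gamma,\Aut(\mu))$ with the Baire property. Then there is a Cantor set $K\subseteq B$ of pairwise disjoint actions such that $I(\pi)\cong I(\sigma)$ for all $\pi,\sigma\in K$.
\end{thm}

\begin{cor}
On no non-meagre Borel subset of $\Aut(\mu)$ is conjugacy Borel reducible to unitary equivalence of sequences of operators, or to equivalence of measures. In particular, this applies to the rank one transformations.
\end{cor}

The theorem also compares conjugacy with the coarser relation of {\em topological similarity} from \cite{rosendal}, which holds when $\pi(\gamma)\mapsto\sigma(\gamma)$ is a well-defined isomorphism of topological groups. Actions with equivalent Koopman representations are topologically similar. So, for $\Gamma$ as above, every comeagre set contains continuum many actions that are topologically similar but pairwise disjoint.

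For the Urysohn space, we only need $\Gamma$ to be infinite.

\begin{thm}\label{urysohn}
Let $\Gamma$ be a countably infinite group and let $I$ be a unitary invariant on a non-meagre set $B\subseteq\Rep(\Gamma,\Isom(\U))$ with the Baire property. Then there is a Cantor set $K\subseteq B$ such that, for distinct $\pi,\sigma\in K$, we have $I(\pi)\cong I(\sigma)$, while no orbit of $\pi$ is equivariantly isometric to an orbit of $\sigma$.
\end{thm}

By contrast, the hypothesis on the centre cannot be omitted from Theorem \ref{main}, even for amenable groups. In this respect, unitary invariants behave differently from countable structures.

\begin{prop}\label{positive}
Let $\Gamma$ be a free group of finite rank at least $2$ or Hall's universal locally finite group. Then the Koopman representation is a complete invariant on a comeagre subset of $\Rep(\Gamma,\Aut(\mu))$.
\end{prop}

Both theorems follow from a criterion for arbitrary Polish group actions, Theorem \ref{criterion}. The idea is to measure the distance between two points of an orbit by how close to $1$ an element carrying one to the other can be. With this distance, a unitary equivalence class embeds uniformly into Hilbert space, and so cannot accommodate large expander graphs. We show that conjugacy classes in the two spaces above do accommodate them. For $\Aut(\mu)$, which is itself a subgroup of $\ku U$, the expanders appear only after dividing by the centraliser of the action. This is where the centre of $\Gamma$ is used.

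Several ingredients come from elsewhere. Lemma \ref{continuity} is a form of Hjorth's continuity lemma for homomorphisms of orbit equivalence relations \cite{hjorthbook}. Metric non-embeddability was used to prove non-reducibility between $\ell^p$-like equivalence relations in \cite{DH,ding}. Our expanders are a variant of the quotients of the Hamming cube by codes studied by S. Khot and A. Naor \cite{KN}. The distance in Lemma \ref{poincare} is essentially that of D. Bures \cite{bures}, and the incompatibility of expanders with non-commutative $L^1$-spaces appears in work of N. Ozawa \cite{ozawa}. For Abelian groups, Lemma \ref{centre} is close to the results on generic centralisers in \cite{MT}. Our reference for Baire category is \cite{kechris}.

\section{An obstruction to unitary classification}

We write $c\sim c'$ for adjacency in a graph and $\E_{c,c'}$ for the average over all ordered pairs of vertices.

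\begin{defi}
A finite graph $\Omega$ is an {\em expander} if every map $f$ from $\Omega$ to a Hilbert space satisfies
$$
\E_{c,c'}\|f(c)-f(c')\|^2\leq 4\max_{c\sim c'}\|f(c)-f(c')\|^2.
$$
\end{defi}

Such a graph is connected. We allow loops and impose no bound on the degrees.

\begin{lemma}\label{code}
Let $p$ be a prime and $E$ a finite elementary Abelian $p$-group. Let $r>1$ and $m\geq\max(r,|E|)$ be powers of $p$, and let $M$ be the field with $m$ elements. There is a subgroup $L\leq E^M$ with $|L|\leq m^r$ such that $\Omega=E^M$ is an expander for the adjacency
$$
c\sim c'\iff c-c'\in L\ \text{ or $c$ and $c'$ differ in at most $m/r$ coordinates.}
$$
\end{lemma}

\begin{proof}
Fix an additive surjection $\tau\colon M\to E$ and let $L$ consist of the maps $i\mapsto\tau(q(i))$, where $q$ is a polynomial over $M$ of degree less than $r$. By interpolation, $L$ projects onto $E^J$ whenever $J\subseteq M$ and $|J|\leq r$.

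Let $l$ be uniformly distributed in $L$. Let $t$ be obtained by choosing uniformly a set $J\subseteq M$ of size $m/r$ and then an element of $E^M$ supported in $J$. Suppose $\chi$ is a character of $E^M$ that is non-trivial on exactly $k\geq1$ coordinates. Both $\E\chi(l)$ and $\E\chi(t)$ lie in $[0,1]$. If $k\leq r$, then $\chi$ is non-trivial on $L$, so $\E\chi(l)=0$. If $k>r$, then $\E\chi(t)$ is the probability that $J$ misses these $k$ coordinates, which is at most $(1-1/r)^k<1/2$. So, for $c$ uniformly distributed in $\Omega$, Parseval's identity gives
\begin{align*}
\E\|f(c+l)-f(c)\|^2&+\E\|f(c+t)-f(c)\|^2\\
&=\sum_{\chi\neq1}\big(4-2\E\chi(l)-2\E\chi(t)\big)\|\hat f(\chi)\|^2\\
&\geq\sum_{\chi\neq1}\|\hat f(\chi)\|^2=\tfrac12\E_{c,c'}\|f(c)-f(c')\|^2.
\end{align*}
The left hand side is at most $2\max_{c\sim c'}\|f(c)-f(c')\|^2$.
\end{proof}

\begin{cor}\label{far}
For all $n\geq1$ and $\eps>0$, there is an expander in which all but a proportion $\eps$ of the pairs of vertices are at distance greater than $n$.
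\end{cor}

\begin{proof}
Take $E=\Z/2\Z$ and $r\geq4n$. If $c$ and $c'$ are at distance at most $n$, then $c-c'$ differs from an element of $L$ in at most $m/4$ coordinates. By Hoeffding's inequality, the proportion of such pairs is at most $m^r\exp(-m/8)$, which tends to $0$ as $m\to\infty$.
\end{proof}

We now turn to the geometry of unitary equivalence classes. Fix an orthonormal basis $(e_i)_{i\geq1}$ of $\ku H$ and the unit vector $\xi=\sum_i2^{-i/2}e_i\otimes e_i\in\ku H\otimes\ku H$. For a bounded operator $u$, set $\|u\|_\xi=\|(u\otimes1)\xi\|$. This norm is unchanged when $u$ is multiplied on the left by a unitary. On the unit ball, it is complete and induces the strong operator topology. For $a,b\in\ku U^\N$, put
$$
\rho(a,b)=\inf\{\|u-1\|_\xi\mid u\in\ku U\ \&\ u^*au=b\}.
$$
Then $\rho$ is symmetric, satisfies the triangle inequality, and is finite exactly when $a\cong b$. Each equivalence class is $\rho$-separable, since $\rho(u^*au,v^*av)\leq\|u-v\|_\xi$. Also, each set $\{(a,b)\mid\rho(a,b)<\eps\}$ is analytic.

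\begin{lemma}\label{poincare}
Let $\Omega$ be an expander and let $a^c\in\ku U^\N$, $c\in\Omega$, satisfy $\rho(a^c,a^{c'})\leq\eps$ whenever $c\sim c'$. Then $\E_{c,c'}\,\rho(a^c,a^{c'})^2\leq8\eps$.
\end{lemma}

\begin{proof}
As $\Omega$ is connected, we can write $a^c=u_c^*au_c$ for a single sequence $a$. Let $\ku N$ be the von Neumann algebra of operators commuting with all $a_k$, and set $\ku M=(\ku N\otimes1)'$, so that $\ku M'=\ku N\otimes1$. The unitaries conjugating $a^c$ to $a^{c'}$ are the $u_c^*wu_{c'}$ with $w$ unitary in $\ku N$. Hence, with $\eta_c=(u_c\otimes1)\xi$,
\begin{equation}\label{bures}
\rho(a^c,a^{c'})=\inf\{\|w\eta_{c'}-\eta_c\|\mid w\text{ unitary in }\ku M'\}.
\end{equation}
Let $\varphi_c$ be the vector state of $\ku M$ given by $\eta_c$. It is unchanged if $\eta_c$ is moved by a unitary of $\ku M'$, so $\|\varphi_c-\varphi_{c'}\|\leq2\rho(a^c,a^{c'})$.

By the theory of the standard form \cite[Lemma 2.10]{haagerup}, there is a representation of $\ku M$ on a Hilbert space $\ku K$ in which every normal state $\varphi$ is given by a unit vector $\zeta_\varphi$, in such a way that $\|\zeta_\varphi-\zeta_\psi\|^2\leq\|\varphi-\psi\|$. Put $f(c)=\zeta_{\varphi_c}$. Then $\|f(c)-f(c')\|^2\leq2\eps$ for $c\sim c'$, and it remains to show that
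\begin{equation}\label{lower}
\rho(a^c,a^{c'})\leq\|f(c)-f(c')\|\qquad\text{for all }c,c'.
\end{equation}

Since $f(c)$ and $\eta_c$ give the same state, the map $yf(c)\mapsto y\eta_c$, $y\in\ku M$, extends to a partial isometry $s_c\colon\ku K\to\ku H\otimes\ku H$ vanishing on $(\ku Mf(c))^\perp$. It intertwines the two representations of $\ku M$, and $s_c^*\eta_c=f(c)$. So $s_cs_{c'}^*$ is a contraction in $\ku M'$ with
$$
\langle s_cs_{c'}^*\eta_{c'},\eta_c\rangle=\langle f(c'),f(c)\rangle.
$$
By the Russo--Dye theorem \cite{RD}, the unit ball of $\ku M'$ is the closed convex hull of its unitaries. Therefore the supremum of ${\rm Re}\langle w\eta_{c'},\eta_c\rangle$ over unitaries $w\in\ku M'$ is at least ${\rm Re}\langle f(c'),f(c)\rangle$. As all four vectors have norm $1$, this and (\ref{bures}) give (\ref{lower}).
\end{proof}

For the rest of the section, $G$ is a Polish group acting continuously on a Polish space $\ku X$. The next lemma says that, generically, a unitary invariant is locally uniformly continuous along orbits.

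\begin{lemma}\label{continuity}
Let $B$ be a dense $G_\delta$ subset of a non-empty open set $U_0\subseteq\ku X$, let $I$ be a continuous unitary invariant on $B$, and let $\eps>0$. There are a set $B'\subseteq B$ comeagre in $U_0$, open sets $U_1\subseteq U_2\subseteq\ldots\subseteq U_0$ whose union is dense in $U_0$, and neighbourhoods $V_k$ of $1\in G$ such that, for all $k\geq 1$,
$$
x,y\in U_k\cap B'\ \ \&\ \ y\in V_kx\quad\Longrightarrow\quad\rho(I(x),I(y))<\eps.
$$
\end{lemma}

\begin{proof}
Fix a basis $(N_k)_{k\geq1}$ of open neighbourhoods of $1\in G$ with $N_{k+1}^2\subseteq N_k$. Let $B_k$ be the set of $x\in B$ such that, for comeagre many $g\in N_k$, we have $gx\in B$ and $\rho(I(gx),I(x))<\eps/2$. The sets $B_k$ increase with $k$ and are analytic \cite[(29.22)]{kechris}. We claim that $C=U_0\setminus\bigcup_kB_k$ is meagre.

The map $(g,x)\mapsto gx$ is continuous and open. So, by the Kuratowski--Ulam theorem, for generic $x\in B$ the set $\{g\mid gx\in B\}$ is comeagre in the open set $G(x)=\{g\mid gx\in U_0\}$. Fix such an $x$. As the class of $I(x)$ is $\rho$-separable, $\{g\mid gx\in B\}$ is a countable union of analytic sets $A_n$ such that $\rho(I(gx),I(hx))<\eps/2$ for all $g,h\in A_n$. A generic $g\in G(x)$ belongs to some $A_n$ that is comeagre in a neighbourhood $N_kg$ of $g$, and then $gx\in B_k$. By Kuratowski--Ulam again, the set $\{(g,x)\mid x\in U_0\ \&\ gx\in C\}$ is meagre. This would be impossible if $C$ were comeagre in a non-empty open subset of $U_0$, so the claim follows.

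Let $U_k$ be the largest open subset of $U_0$ in which $B_k$ is comeagre, and set
$$
B'=B\setminus\bigcup_k(U_k\setminus B_k),\qquad V_k=N_{k+1}.
$$
Suppose $x,y\in U_k\cap B'$ and $y=gx$ with $g\in V_k$. Then $x,y\in B_k$. So, for generic $h\in V_k$, the point $hy=hgx$ lies in $B$, and $I(hy)$ is at distance less than $\eps/2$ from both $I(x)$ and $I(y)$.
\end{proof}

We can now formulate the obstruction. In it, a family of open sets specifies the sense in which the vertices of an expander are to be far apart.

\begin{defi}\label{expanding}
Let $\ku O$ be a family of open subsets of $\ku X\times\ku X$ that is invariant under $G\times G$. The action is {\em $\ku O$-expanding} if the following holds. For every non-empty open $U\subseteq\ku X$, open neighbourhood $V$ of $1\in G$, finite intersection $O$ of members of $\ku O$, and $\eps>0$, there are $x\in\ku X$, an expander $\Omega$ and elements $g_c\in G$, $c\in\Omega$, such that
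\begin{enumerate}
\item $g_cx\in U$ for all $c$;
\item $g_{c'}y\in Vg_cy$ for all $c\sim c'$ and all $y$ in some neighbourhood of $x$;
\item $(g_cx,g_{c'}x)\in O$ for all but a proportion $\eps$ of the pairs $(c,c')$.
\end{enumerate}
\end{defi}

\begin{thm}\label{criterion}
Suppose the action is $\ku O$-expanding, and that $R=\bigcap_jO_j$ is a countable intersection of members of $\ku O$ that misses the diagonal. Let $I$ be a unitary invariant on a non-meagre set $B\subseteq\ku X$ with the Baire property. Then there is a Cantor set $K\subseteq B$ such that $(x,y)\in R$ and $I(x)\cong I(y)$ for all distinct $x,y\in K$.
\end{thm}

\begin{proof}
Shrinking $B$, we may assume that it is a dense $G_\delta$ subset of a non-empty open set $U_0$ and that $I$ is continuous. For each $n\geq1$, apply Lemma \ref{continuity} with $\eps=4^{-n}$ to obtain $B'_n$, $(U_{n,k})_k$ and $(V_{n,k})_k$. Choose dense open subsets $D_n$ of $U_0$ with $\bigcap_nD_n\subseteq\bigcap_nB_n'$, and fix a complete compatible metric on $\ku X$.

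\medskip
\noindent{\em The construction.} We define expanders $\Omega_n$, elements $g^n_c\in G$ for $c\in\Omega_n$, and non-empty open sets $W_n$. For $s\in\Omega_1\times\ldots\times\Omega_n$, we write $g_s=g^1_{s_1}\cdots g^n_{s_n}$, and we shall have $g_sW_n\subseteq U_0$. We begin with $W_0=U_0$ and $g_\emptyset=1$.

At stage $n$, let $s$ and $s'$ range over the finite set $\Omega_1\times\ldots\times\Omega_{n-1}$. Choose a non-empty open set $U$ and an index $k$ such that, for every $s$,
$$
g_s\overline U\subseteq g_sW_{n-1}\cap D_n\cap U_{n,k}\qquad\text{and}\qquad{\rm diam}(g_sU)<1/n.
$$
Choose an open neighbourhood $V$ of $1$ with $g_sVg_s\inv\subseteq V_{n,k}$ for every $s$, and put
$$
O=\bigcap_{j\leq n}\bigcap_{s,s'}(g_s,g_{s'})\inv O_j.
$$
Apply Definition \ref{expanding} to $U$, $V$, $O$ and $\eps=1/n$. This gives $\Omega_n$, elements $g_c^n$ and a point $x$. Let $W_n$ be an open neighbourhood of $x$ so small that (2) holds for all $y\in W_n$, that $g^n_cW_n\subseteq U$ for all $c$, and that $g^n_cW_n\times g^n_{c'}W_n\subseteq O$ for all but a proportion $1/n$ of the pairs.

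For $\omega\in\prod_n\Omega_n$, let $x_\omega$ be the unique point of $\bigcap_ng_{\omega|n}W_n$. It lies in $\bigcap_nB_n'$ and depends continuously on $\omega$. So $a(\omega)=I(x_\omega)$ is continuous too.

If $\omega$ and $\omega'$ agree beyond the $n$th coordinate, then $g_{\omega'|n}g_{\omega|n}\inv x_\omega$ belongs to $g_{\omega'|j}W_j$ for all $j\geq n$, and thus equals $x_{\omega'}$. Suppose now that they differ only in the $n$th coordinate, where they take adjacent values $c$ and $c'$. Put $s=\omega|(n-1)$ and $y=g_{\omega|n}\inv x_\omega\in W_n$. With $U$, $V$ and $k$ as at stage $n$, both $x_\omega$ and $x_{\omega'}$ lie in $g_sU\subseteq U_{n,k}$, and
$$
x_{\omega'}=g_sg^n_{c'}y\in g_sVg^n_cy\subseteq V_{n,k}x_\omega.
$$
Consequently, for such $\omega$ and $\omega'$,
\begin{equation}\label{edge}
\rho(a(\omega),a(\omega'))<4^{-n}.
\end{equation}

\medskip
\noindent{\em Random pairs.} Let $\omega$ and $\omega'$ now be independent, each distributed according to the product of the uniform measures on the $\Omega_n$. For $n\geq j$, the probability that $(x_\omega,x_{\omega'})\notin O_j$ is at most $1/n$. Hence $(x_\omega,x_{\omega'})\in R$ almost surely.

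To compare the invariants, consider the hybrids
$$
\omega^n=(\omega'_1,\ldots,\omega'_n,\omega_{n+1},\omega_{n+2},\ldots),
$$
so that $\omega^0=\omega$ and $\omega^n\to\omega'$. Put $\rho_n=\rho(a(\omega^{n-1}),a(\omega^n))$. This is a random variable, since analytic sets are measurable. Conditioning on all coordinates but the $n$th, we get from (\ref{edge}) and Lemma \ref{poincare} that $\E\rho_n^2\leq8\cdot4^{-n}$. So $\sum_n\rho_n<\infty$ almost surely.

When the sum is finite, choose unitaries $u_n$ with $u_n^*a(\omega^{n-1})u_n=a(\omega^n)$ and $\sum_n\|u_n-1\|_\xi<\infty$, and set $v_n=u_1\cdots u_n$. Since $\|v_n-v_{n-1}\|_\xi=\|u_n-1\|_\xi$, the $v_n$ converge strongly to an isometry $v$. Passing to the limit in $a(\omega)v_n=v_na(\omega^n)$, we obtain $a(\omega)v=va(\omega')$. Thus, viewed as a unitary representation of the free group on countably many generators, $a(\omega')$ is equivalent to a subrepresentation of $a(\omega)$. By symmetry, the converse also holds almost surely. The Schr\"oder--Bernstein theorem for unitary representations now shows that $a(\omega)\cong a(\omega')$ almost surely.

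\medskip
\noindent{\em The Cantor set.} Let $\nu$ be the distribution of $x_\omega$. By Fubini's theorem and inner regularity, there is a compact set $K_0\subseteq B$ with $\nu(K_0)>0$ on which all values of $I$ are equivalent. We may assume that $\nu$ is positive on every non-empty relatively open subset of $K_0$. As $R$ is conull for $\nu\times\nu$, its trace on $K_0\times K_0$ is a dense $G_\delta$ there. As $R$ misses the diagonal, $K_0$ has no isolated points. The Kuratowski--Mycielski theorem \cite[(19.1)]{kechris} provides the required $K\subseteq K_0$.
\end{proof}

\section{Non-classification of measure-preserving actions}

In this section, $G=\Aut(\mu)$ and $\Gamma$ is a countable amenable group with infinite centre $Z$. We first show that, after a small perturbation, central elements can imitate certain finite groups commuting with an action.

\begin{lemma}\label{centre}
There is a prime $p$ with the following property. Suppose $A$ is a finite elementary Abelian $p$-group and that $\pi_1\in\Rep(\Gamma,G)$ and $\alpha\in\Rep(A,G)$ have commuting images. Then every neighbourhood of $(\pi_1,\alpha)$ in $\Rep(\Gamma,G)\times G^A$ contains a point of the form $\big(\pi,(\pi(z_a))_{a\in A}\big)$ with all $z_a\in Z$.
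\end{lemma}

\begin{proof}
If $Z$ has infinitely many elements of some prime order, let $p$ be such a prime and call this the torsion case. Otherwise, each map $z\mapsto z^n$, $n\geq1$, is finite-to-one on $Z$, and we let $p=2$.

Let $a_1,\ldots,a_k$ be a basis of $A$, and fix a finite set $S\subseteq\Gamma$, a finite algebra $\ku P$ and $\delta>0$. By continuity of multiplication in $G$, it is enough to find $\pi$ and $z_1,\ldots,z_k\in Z$ such that
\begin{equation}\label{approx}
\mu(\pi(\gamma)\inv P\triangle t\inv P)\leq3\delta\qquad(P\in\ku P)
\end{equation}
whenever $(\gamma,t)$ is one of the pairs $(s,\pi_1(s))$, $s\in S$, or $(z_j,\alpha(a_j))$, $j\leq k$.

Let $N=p$ in the torsion case, and let $N>1/\delta$ be an integer otherwise. For any finite $F\subseteq\Gamma$, there is $z\in Z$, of order $p$ in the torsion case, such that $F,Fz,\ldots,Fz^{N-1}$ are pairwise disjoint. Indeed, only finitely many of the infinitely many candidates have $z^n\in F\inv F$ for some $0<n<N$. Start with a non-empty finite set $F$ satisfying $|F\setminus s\inv F|\leq\delta|F|$ for all $s\in S$, and apply this remark $k$ times. We obtain $z_1,\ldots,z_k$ such that the products
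$$
fz_1^{n_1}\cdots z_k^{n_k}\qquad(f\in F,\ 0\leq n_j<N)
$$
are all distinct. Let $F'$ be the set of these products and define $v\colon F'\to G$ by
$$
v(fz_1^{n_1}\cdots z_k^{n_k})=\pi_1(f)\,\alpha(n_1a_1+\ldots+n_ka_k).
$$
For each pair $(\gamma,t)$ listed above, all but a proportion $\delta$ of the elements $e\in F'$ satisfy $\gamma e\in F'$ and $v(\gamma e)=tv(e)$.

Let $\Gamma$ act on $Y=[0,1]^\Gamma$, with the product of Lebesgue measures, by $(\gamma y)(\gamma')=y(\gamma\inv\gamma')$. Let $e(y)$ be the point of $F'$ at which $y$ is smallest. It is uniformly distributed in $F'$. Moreover, $e(\gamma y)=\gamma e(y)$ whenever the minimum of $y$ on $F'\cup\gamma\inv F'$ is attained in $F'\cap\gamma\inv F'$. For a listed pair $(\gamma,t)$, this fails with probability at most $2\delta$. Hence $v(e(\gamma y))=tv(e(y))$ outside a set of measure at most $3\delta$.

Define a measure-preserving action of $\Gamma$ on $X\times Y$ by
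$$
\tilde\pi(\gamma)(x,y)=\big(v(e(\gamma y))\,v(e(y))\inv x,\ \gamma y\big).
$$
If $\phi$ is the projection to $X$, then $\phi\tilde\pi(\gamma)=t\phi$ outside a set of measure at most $3\delta$, for each listed pair. Choose an isomorphism $\theta\colon X\times Y\to X$ that agrees with $\phi$ on the finite algebra generated by $\ku P$ and the $t\inv\ku P$. Then $\pi=\theta\tilde\pi\theta\inv$ satisfies (\ref{approx}).
\end{proof}

We next describe the open sets that will witness disjointness. Let $f,f'\colon X\to[-1,1]$ be simple functions of mean zero. For tuples $u,u'\in G^J$, with $J$ finite and non-empty, put
$$
\beta_{f,f'}(u,u')=\sup_\lambda\Big|\frac1{|J|}\sum_{j\in J}\int f(u_jx)f'(u'_jx')\,d\lambda(x,x')\Big|,
$$
where $\lambda$ ranges over all couplings. This is continuous in $(u,u')$, because replacing $u_j$ by $v_j$ changes the $j$th integral by at most $\|f\circ u_j-f\circ v_j\|_1$, and similarly for $u'_j$. For $\eta>0$, let $O(f,f',\eta)$ be the open set of pairs of actions $(\pi,\sigma)$ such that
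$$
\beta_{f,f'}\big((\pi(\gamma_j))_j,(\sigma(\gamma_j))_j\big)<\eta
$$
for some finite tuple $(\gamma_j)$ in $\Gamma$. The family $\ku O$ of all these sets is invariant under $G\times G$, as
$$
(g,g')\inv O(f,f',\eta)=O(f\circ g,f'\circ g',\eta).
$$

\begin{prop}\label{aut expanding}
The action of $G$ on $\Rep(\Gamma,G)$ is $\ku O$-expanding.
\end{prop}

\begin{proof}
Let $U$, $V$, $O$ and $\eps$ be given, and let $p$ be the prime from Lemma \ref{centre}. Choose $\eta>0$ and a finite set $\ku F$ of simple functions as above such that $O$ contains $\bigcap_{f,f'\in\ku F}O(f,f',\eta)$. Pick a mixing action $\pi_0\in U$. Then choose a finite set $S\subseteq\Gamma$, a finite algebra $\ku P_0$ for which all $f\in\ku F$ are measurable, and a power $r>1$ of $p$, such that
\begin{itemize}
\item $\pi\in U$ whenever $\pi(s)\inv P=\pi_0(s)\inv P$ for all $s\in S$ and $P\in\ku P_0$;
\item $h\in V$ whenever $\mu(h\inv P\triangle P)\leq1/r$ for all $P\in\ku P_0$.
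\end{itemize}
Let $\ku P$ be the algebra generated by $\ku P_0$ and the $\pi_0(s)\inv\ku P_0$, $s\in S$.

Let $E$ be an elementary Abelian $p$-group with $|E|>8/\eta^2$. Since $\pi_0$ is mixing and $Z$ is infinite, there are $w_b\in Z$, $b\in E$, such that, for each $f\in\ku F$, the functions $f\circ\pi_0(w_b)$ have pairwise inner products of modulus less than $1/|E|$. Their average
$$
\bar f=\frac1{|E|}\sum_{b\in E}f\circ\pi_0(w_b)
$$
then satisfies $\|\bar f\|_1\leq\|\bar f\|_2\leq(2/|E|)^{1/2}<\eta/2$.

\medskip
\noindent{\em The expander.} For a large power $m$ of $p$, let $M$, $L$ and $\Omega=E^M$ be as in Lemma \ref{code}. Call a pair $(c,c')\in\Omega^2$ {\em balanced} if, for all $l,l'\in L$ and $i,i'\in M$, the empirical distribution of the $m$ points
$$
\big((c+l)(i+j),\ (c'+l')(i'+j)\big)\in E\times E,\qquad j\in M,
$$
is within $\eta/2$ of the uniform distribution in $\ell^1$-norm. For fixed $l,l',i,i'$ and a uniformly random pair $(c,c')$, these points are independent and uniformly distributed. By Hoeffding's inequality and a union bound, the proportion of unbalanced pairs is at most
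$$
m^{2r+2}\cdot2|E|^2\exp\big(-m\eta^2/(2|E|^4)\big).
$$
Fix $m$ so large that this is less than $\eps$.

\medskip
\noindent{\em The conjugating elements.} Let $A=L\times M$, an elementary Abelian $p$-group, and give $X_1=X\times L\times M$ the product of $\mu$ and the uniform measures. Let $\pi_1$ be the action of $\Gamma$ on $X_1$ by $\pi_0$ in the first coordinate, and let $\alpha$ be the action of $A$ by translation in the other two. For $c\in\Omega$, define $\phi_c\colon X_1\to X$ by
$$
\phi_c(x,l,i)=\pi_0\big(w_{(c+l)(i)}\big)x.
$$
This map preserves the measure, and $\phi_c\pi_1(\gamma)=\pi_0(\gamma)\phi_c$ because the $w_b$ are central. Choose an isomorphism $g_c\colon X_1\to X$ that agrees with $\phi_c$ on $\ku P$. By identifying $X_1$ with $X$ once and for all, we regard the $g_c$, $\pi_1(\gamma)$ and $\alpha(a)$ as elements of $G$. We claim that
\begin{itemize}
\item[(a)] $g_c\cdot\pi_1\in U$ for all $c$;
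\item[(b)] if $c\sim c'$, then $g_{c'}\alpha(a)g_c\inv\in V$ for some $a\in A$;
\item[(c)] if $(c,c')$ is balanced and $f,f'\in\ku F$, then
$$
\beta_{f,f'}\big((g_c\alpha(0,j)g_c\inv)_{j\in M},\ (g_{c'}\alpha(0,j)g_{c'}\inv)_{j\in M}\big)<\eta.
$$
\end{itemize}

For (a), note that, if $s\in S$ and $P\in\ku P_0$, then
$$
g_c\pi_1(s)\inv g_c\inv P=g_c\pi_1(s)\inv\phi_c\inv P=g_c\phi_c\inv\pi_0(s)\inv P=\pi_0(s)\inv P.
$$

For (b), put $h=g_{c'}\alpha(a)g_c\inv$. For $P\in\ku P_0$, the measure of $h\inv P\triangle P$ equals that of $(\phi_{c'}\alpha(a))\inv P\triangle\phi_c\inv P$. If $c-c'\in L$, take $a=(c-c',0)$, so that $\phi_{c'}\alpha(a)=\phi_c$. Otherwise, take $a=0$. Then $\phi_{c'}$ and $\phi_c$ differ only where $c(i)\neq c'(i)$, which is a set of measure at most $1/r$. In both cases, $h\in V$.

For (c), we use $f\circ g_c=f\circ\phi_c$ and $f'\circ g_{c'}=f'\circ\phi_{c'}$ to change variables. We must then bound the integral, against a coupling on $X_1\times X_1$, of the function
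$$
\big((x,l,i),(x',l',i')\big)\ \longmapsto\ \frac1m\sum_{j\in M}f\big(\pi_0(w_{(c+l)(i+j)})x\big)\,f'\big(\pi_0(w_{(c'+l')(i'+j)})x'\big).
$$
As $(c,c')$ is balanced, this function is everywhere within $\eta/2$ of $\bar f(x)\bar f'(x')$. Its integral therefore has modulus at most $\eta/2+\|\bar f\|_1<\eta$, whatever the coupling.

\medskip
\noindent{\em The perturbation.} With the $g_c$ fixed, (a)--(c) define an open neighbourhood of $(\pi_1,\alpha)$ in $\Rep(\Gamma,G)\times G^A$. By Lemma \ref{centre}, there are $z_a\in Z$ such that the set $W$ of all $\pi$ for which $\big(\pi,(\pi(z_a))_a\big)$ lies in this neighbourhood is non-empty. It is also open. For any $\pi\in W$, conditions (1) and (3) of Definition \ref{expanding} follow from (a) and (c). Finally, as $z_a$ is central, conjugation by $\pi(z_a)$ fixes $\pi$. So, if $c\sim c'$, then (b) gives $a$ such that
$$
g_{c'}\cdot\pi=\big(g_{c'}\pi(z_a)g_c\inv\big)\cdot(g_c\cdot\pi)\in V\cdot(g_c\cdot\pi).
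$$
This holds throughout $W$, which is condition (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $R$ be the intersection of the sets $O(f,f',1/n)$, where $n\geq1$ and $f,f'$ range over the functions $1_P-\mu(P)$, for $P$ in a countable dense algebra. Suppose $(\pi,\sigma)\in R$ and $\lambda$ is a coupling invariant under $\pi\times\sigma$. For this $\lambda$, each integral in the definition of $\beta_{f,f'}$ equals $\int f\otimes f'\,d\lambda$, which must therefore vanish. Hence $\lambda=\mu\times\mu$. So $R$ consists of disjoint pairs and, in particular, misses the diagonal. Now apply Proposition \ref{aut expanding} and Theorem \ref{criterion}.
\end{proof}

\section{Non-classification of isometric actions}

Now let $G=\Isom(\U)$ and let $\Gamma$ be any countably infinite group. Here the expanders can be built directly into the metric, and no centraliser is needed. For $x,y\in\U$, let $O(x,y)$ be the open set of pairs of actions $(\pi,\sigma)$ such that
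$$
\big|d(\pi(\gamma)x,x)-d(\sigma(\gamma)y,y)\big|>1/4\qquad\text{for some }\gamma\in\Gamma.
$$
The family $\ku O$ of these sets is invariant under $G\times G$.

\begin{prop}\label{iso expanding}
The action of $G$ on $\Rep(\Gamma,G)$ is $\ku O$-expanding.
\end{prop}

\begin{proof}
Let $U$, $V$, $O$ and $\eps$ be given and pick $\pi_0\in U$. Choose $\delta>0$, a non-empty finite set $A\subseteq\U$ and a finite symmetric set $S\subseteq\Gamma$ containing $1$, such that $O\supseteq\bigcap_{x,y\in A}O(x,y)$ and
\begin{itemize}
\item $\pi\in U$ whenever $d(\pi(s)a,\pi_0(s)a)\leq\delta$ for all $s\in S$ and $a\in A$;
\item $h\in V$ whenever $d(ha,a)\leq\delta$ for all $a\in A$.
\end{itemize}
Put $A'=\pi_0(S)A$ and $\ell=\max(1,{\rm diam}\,A')$, so that $\ell=1$ in the case of the sphere. Fix an integer $n\geq\ell/\delta$ and let $T=S^n$. Let $\Omega$ be the expander given by Corollary \ref{far} for $n$ and $\eps$. As $\Gamma$ is infinite and $T$ is finite and symmetric, we can successively choose elements $\gamma_c\in\Gamma$, $c\in\Omega$, such that
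\begin{equation}\label{sparse}
\gamma_c\notin T^2\qquad\text{and}\qquad\gamma_c\notin T\gamma_{c'}^{\pm1}T\quad\text{for }c'\neq c.
\end{equation}

On the set $Y=\Gamma\times A'\times\Omega$, consider the following weighted edges:
\begin{itemize}
\item[(i)] from $(\gamma,a,c)$ to $(\gamma,a',c)$, of length $d(a,a')$;
\item[(ii)] from $(\gamma s,a,c)$ to $(\gamma,\pi_0(s)a,c)$, of length $\delta$, for $s\in S$ and $a\in A$;
\item[(iii)] from $(\gamma,a,c)$ to $(\gamma,a,c')$, of length $\delta$, for $c\sim c'$;
\item[(iv)] from $(\gamma,a,c)$ to $(\gamma\gamma_c,a,c)$, of length $\ell/2$.
\end{itemize}
Edges may be traversed in either direction. Let $\partial$ be the minimum of $\ell$ and the path distance. This is a metric, and it is invariant under the left action of $\Gamma$ on the first coordinate.

A path of length less than $\ell$ has fewer than $n$ edges of each of the types (ii) and (iii), and at most one of type (iv). If it has none of type (iv), it multiplies the first coordinate on the right by an element of $T$. If it has one, with third coordinate $c$, it multiplies it by an element of $T\gamma_c^{\pm1}T$. We draw two conclusions.

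First, for each $c$, the map $a\mapsto(1,a,c)$ is an isometric embedding of $A'$. Indeed, by (\ref{sparse}), a path from $(1,a,c)$ to $(1,a',c)$ of length less than $\ell$ has no edge of type (iv). The map $Y\to\U$ sending $(\gamma,b,c')$ to $\pi_0(\gamma)b$ preserves the length of edges of type (i) and collapses those of types (ii) and (iii). So the path has length at least $d(a,a')$.

Second, if $c$ and $c'$ are at distance greater than $n$ in $\Omega$, then
\begin{equation}\label{displacement}
\partial\big((\gamma_c,x,c),(1,x,c)\big)\leq\ell/2\qquad\text{and}\qquad\partial\big((\gamma_c,y,c'),(1,y,c')\big)=\ell
\end{equation}
for all $x,y\in A$. The inequality comes from an edge of type (iv). For the equality, note that, by (\ref{sparse}), a path of length less than $\ell$ would have to use an edge of type (iv) with third coordinate $c$. Reaching it would take more than $n$ edges of type (iii).

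Embed $Y$ in $\U$ so that the action on $Y$ extends to some $\pi\in\Rep(\Gamma,G)$. Choose $g_c\in G$ with $g_c(1,a,c)=a$ for all $a\in A'$. The edges of type (ii) show that $g_c\cdot\pi\in U$. Those of type (iii) show that $g_{c'}g_c\inv\in V$ whenever $c\sim c'$. Finally, as $\ell/2>1/4$, (\ref{displacement}) shows that $(g_c\cdot\pi,g_{c'}\cdot\pi)\in O$ whenever $c$ and $c'$ are at distance greater than $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{urysohn}]
Let $R$ be the intersection of the $O(x,y)$ for $x$ and $y$ in a countable dense subset of $\U$. If $(\pi,\sigma)\in R$, then, by approximation,
$$
\sup_{\gamma\in\Gamma}\big|d(\pi(\gamma)x,x)-d(\sigma(\gamma)y,y)\big|\geq1/4
$$
for all $x,y\in\U$. So no orbit of $\pi$ is equivariantly isometric to an orbit of $\sigma$, and $R$ misses the diagonal. Now apply Proposition \ref{iso expanding} and Theorem \ref{criterion}.
\end{proof}

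\section{More on unitary invariants}

It remains to exhibit groups whose generic measure-preserving actions do have a spectral classification. Recall that Hall's group \cite{hall} is the countable locally finite group $\Gamma$ with the following property: whenever a finite subgroup $\Delta\leq\Gamma$ is embedded in a finite group $\Lambda$, the inclusion of $\Delta$ in $\Gamma$ extends to an embedding of $\Lambda$ in $\Gamma$. Being locally finite, it is amenable.

\begin{proof}[Proof of Proposition \ref{positive}]
Let $G=\Aut(\mu)$. Suppose that $\pi,\sigma\in\Rep(\Gamma,G)$ have dense images and that a unitary $u$ intertwines their Koopman representations. Since $G$ is closed in the unitary group of $L^2(\mu)$, conjugation by $u$ is an automorphism of $G$ carrying $\pi$ to $\sigma$. By S. J. Eigen \cite{eigen}, every automorphism of $G$ is inner, so $\pi$ and $\sigma$ are conjugate. It thus suffices to see that a generic $\pi$ has dense image. For free groups, this follows from V. S. Prasad's theorem \cite{prasad} that a generic pair generates a dense subgroup of $G$.

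Let $\Gamma$ be Hall's group. By the Baire category theorem, it is enough to find, for non-empty open sets $U\subseteq\Rep(\Gamma,G)$ and $N\subseteq G$, some $\pi\in U$ whose image meets $N$. Pick a free action $\pi_0\in U$ and a finite subgroup $\Delta\leq\Gamma$ such that every $\pi$ whose restriction to $\Delta$ is close enough to that of $\pi_0$ belongs to $U$. Identify $X$ with $\Delta\times[0,1]$ so that $\pi_0|_\Delta$ acts by translation on the first coordinate. Let $\Lambda_n\leq G$ be the finite group of all rigid permutations of the sets $\{\gamma\}\times J$, for $\gamma\in\Delta$ and $J$ a dyadic interval of length $2^{-n}$. These groups contain $\pi_0(\Delta)$ and have dense union, so some $\Lambda=\Lambda_n$ meets $N$.

We may regard $\Lambda$ as a subgroup of $\Gamma$ containing $\Delta$. Co-inducing the action of $\Lambda$ on $X$ gives an action of $\Gamma$ on $X^{\Gamma/\Lambda}$, together with a $\Lambda$-equivariant measure-preserving map $\phi\colon X^{\Gamma/\Lambda}\to X$. Transport this action to $X$ by an isomorphism agreeing with $\phi$ on a sufficiently large finite algebra. The resulting $\pi$ is as close as we like to the given action on $\Lambda$. So $\pi\in U$ and $\pi(\Lambda)$ meets $N$.
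\end{proof}

Two questions are left unanswered here. We do not know exactly which amenable groups have a complete unitary invariant on a comeagre set of measure-preserving actions. Nor do we know whether, for $\Gamma=\Z$, any unitary invariant can improve on Koopman's. Is every unitary invariant on $\Aut(\mu)$ determined, on some comeagre set, by the equivalence class of the Koopman operator?

\end{document}
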